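# Earth Mover's Distance in fixed dimension has (1+ε)-sketches of subpolynomial size

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a linear sketch of size $\Delta^{o(1)}$ that approximates the Earth Mover's Distance on the grid $[\Delta]^d$ within $1\pm\varepsilon$, for every fixed $d$ and $\varepsilon$. Previous sketches needed size $\Delta^{\Omega(1)}$ for any constant factor, even in the plane. For polynomial spread, the *cost* of a minimum bichromatic matching can therefore be tracked within $1\pm\varepsilon$ using $n^{o(1)}$ update time and $n^{o(1)}$ total memory. We also show that maintaining the *matching itself* within any constant factor requires $n^{\Omega(1)}$ changes per update, even on a line.

## 1. Introduction

Take equally many red and blue points, at most $n$ of each, in $[\Delta]^d=\{0,\dots,\Delta-1\}^d$. Let $\mu(x)$ be the number of red points at $x$ minus the number of blue points at $x$. The minimum Euclidean cost of a perfect red–blue matching depends only on $\mu$ and is denoted $\mathrm{EMD}(\mu)$.

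### Previous results

To track this distance under insertions and deletions, Goranci, Kiss, Patel, Seybold, Szilagyi and Zheng [G+] maintain an $O(1/\delta)$-approximate matching in $O(n^\delta/\delta)$ time per update. They show that any fixed ratio below 2 needs $\Omega(n)$ changes to the matching per update. De Berg, Schmidt-Kraepelin and Ștef [BSS] show that a bounded ratio needs $\Omega(\log n)$ changes in the worst case, even without deletions.

For *space*, the same trade-off has stood since 2009.

- Embedding into $\ell_1$ gives an $O(\log\Delta)$-approximation in polylogarithmic space [Ch, IT, I04]. No $\ell_1$-embedding does better ([GO], improving [NS]).
- Andoni, Do Ba, Indyk and Woodruff [ADIW] give an $O(1/\delta)$-approximation in the plane in space $\Delta^\delta$. This is still the best known trade-off; see [PSW, §1.2]. The sketching complexity of planar EMD is Question 7 of the 2006 list [McG].
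- Constant size and constant approximation cannot both be achieved [AKR].
- Andoni, Nikolov, Onak and Yaroslavtsev [ANOY] obtain a $(1+\varepsilon)$-approximation from small hierarchical summaries. Their method needs the input stored or sorted, and it is not a linear sketch.

### New results

**Theorem 1.** For every $d$ there is a constant $C$ with the following property. For all $\varepsilon\in(0,\frac12)$ and $n,\Delta\ge16$, there is a randomized linear sketch of $\mu$ using
$$\exp\!\Big(\varepsilon^{-C}(\log\Delta)^{3/4}(\log\log\Delta)^2\Big)\cdot(\log n)^C$$
bits, including its random seed, from which $\mathrm{EMD}(\mu)$ can be estimated within a factor $1\pm\varepsilon$ with probability at least $0.9$. The same bound holds for the worst-case time of an insertion, a deletion or a query.

This is a one-pass turnstile streaming algorithm. As usual, the updates must not depend on the seed, and the median of independent copies reduces the failure probability.

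**Theorem 2.** Consider a randomized algorithm that maintains a perfect red–blue matching of at most $n$ pairs on a line, under insertions and deletions of pairs. Suppose it makes at most $r\ge1$ edge changes per update, amortized and in expectation. Then its expected approximation ratio is $\Omega\big(\sqrt{\log n/\log(r\log n)}\big)$, even on a grid of size $O(n)$.

So for explicit matchings, update time $n^\delta$ forces ratio $\Omega(\delta^{-1/2})$, and the trade-off of [G+] is necessary up to a square. For the distance itself, Theorem 1 removes the trade-off. Whether polylogarithmic space suffices remains open.

### Approach

We expand $\mu$ in smooth splines over $L\approx\log\Delta$ scales and regard the absolute coefficients as a probability distribution on a tree. Computing EMD becomes a convex problem on this tree. In one *round*, each node samples from its own subtree.

A linear sketch can simulate $T\le L$ rounds in size $\exp(\tilde O(\sqrt{TL}))$ (§6). Bottom-up dynamic programming takes $L$ rounds, which gives nothing. We show that $\tilde O(\sqrt L)$ rounds suffice (§5). The main new tool is a data-dependent preconditioner that satisfies a maximal inequality with no loss in $L$ (§4).

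We borrow several ideas:

- randomly shifted dissections with portals [Ar];
- wavelet expansions of EMD [SJ];
- preconditioned first-order methods for transport [Sh];
- Lipschitz truncation [AF];
- local or nested simulation of iterative algorithms [PR, GC];
- recursive precision sampling [AKO, CCJLW].

**Conventions.** Constants $C$ depend only on $d$ and may change from line to line. Numbered constants are fixed. We assume that $\Delta$ is a large power of two and that $\varepsilon$ is small in terms of $d$. We also assume $\varepsilon\ge1/\log\Delta$, since otherwise we can store $\mu$. It suffices to obtain relative error $C\varepsilon$. An $\ell_1$-sketch detects the case $\mu=0$, so assume $\mu\neq0$. Write $\mathrm{EMD}=\mathrm{EMD}(\mu)$ and note that $\|\mu\|_1\le2\,\mathrm{EMD}$.

## 2. Potentials and certificates

Put $A=\lceil1/\varepsilon\rceil$ and $s_j=2^{-j}\Delta$. Let $L$ be the least integer with $s_L\le\varepsilon^2$, and let $P$ be the least power of two with $P\ge L/\varepsilon$. Then $L=\Theta(\log\Delta)$ and $A,P\le L^C$.

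### Cells and boxes

For $0\le j\le L$, a level-$j$ *cell* is a half-open cube of the grid $s_j\mathbb Z^d$. A level-$j$ *box* is a half-open cube of the grid $Ps_j\mathbb Z^d$ inside the root box $[0,P\Delta)^d$. The boxes form a $2^d$-ary tree, and $v^-$ denotes the parent of $v$.

A cell $Q$ has centre $x_Q$ and side $s_Q$. If $Q$ lies in the root box, $v(Q)$ is the box of the same level containing it. The *ancestors* $Q_0,Q_1,\dots$ of $Q$ are the cells of levels $0,1,\dots$ that contain it, including $Q$ itself. Two level-$j$ cells are $r$ *steps* apart if $\|x_Q-x_R\|_\infty=rs_j$.

For a box $v$, let $I(v)$ be the set of cells of its level that lie in it or touch it. For $R\in I(v)$, let $R^\circ$ be the cell of $v$ nearest to $R$.

For $x\ne x'$ in the root box, let $\tau(x,x')=s_j$, where $j$ is the level of the smallest box containing both points. With $\tau(x,x)=0$, this is an ultrametric.

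Fix an optimal matching, and translate the input by a uniformly random vector in $[\Delta]^d$. Level-$j$ boxes separate two input points $x,x'$ with probability at most $\|x-x'\|_1/(Ps_j)$. For distinct points, therefore,
$$\mathbb E\,\tau(x,x')\le 2L\|x-x'\|_1/P+s_L\le C\varepsilon|x-x'|.$$
With probability at least $0.99$,
$$\sum_{\text{matched }x,x'}\tau(x,x')\le C\varepsilon\,\mathrm{EMD}.\tag{1}$$
We assume (1) from now on.

### Splines

For a level-$j$ cell $R$, let $B_R$ be the tensor-product quadratic B-spline supported on $R$ and the cells touching it. We use three standard facts.

- **(S1)** At each level, the $B_R$ are nonnegative and sum to 1. Also $|\nabla B_R|\le C/s_j$, and $\nabla B_R$ is $C/s_j^2$-Lipschitz.
- **(S2)** The $3^d$ splines that are nonzero on a cell are linearly independent there. By scaling, their coefficients in a linear combination are at most $C$ times its supremum norm on that cell.
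- **(S3)** A combination of level-$(j-1)$ splines is also a combination of level-$j$ splines. Its new coefficient at $R$ is a fixed convex combination of the old coefficients at the cells that contain or touch $R$.

A *potential* is a family of reals $c_v(R)$, for all boxes $v$ and all $R\in I(v)$. It defines a function $\varphi_v=\sum_Rc_v(R)B_R$ on each box $v$. For $v$ of level $j$, define the *increments* $z_v(R)$ by
$$\varphi_v=\varphi_{v^-}+s_j\sum_{R\in I(v)}z_v(R)B_R\quad\text{on }v,\tag{2}$$
where $\varphi_{v^-}=0$ at the root. The map $c\mapsto z$ is a linear bijection, and we use either description.

Let $\Phi(x)=\varphi_v(x)$, where $v$ is the level-$L$ box containing $x$. Then
$$\sum_x\mu(x)\Phi(x)=\sum_{v,R}g_{v,R}\,z_v(R),\qquad g_{v,R}:=s_j\sum_{x\in v}\mu(x)B_R(x).$$
The vector $g$ is linear in $\mu$, and it is the vector we sketch. It is nonzero, as the proof of Lemma 3 shows. Put
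$$\ell(z)=\frac{g\cdot z}{\|g\|_1},\qquad\theta=\frac{\mathrm{EMD}}{\|g\|_1}.$$
A matched pair contributes at most $C|x-x'|$ to $\|g\|_1$ at each level where it shares a box. At all other levels together it contributes at most $2\tau(x,x')$. By (1),
$$\theta\ge 1/(CL).\tag{3}$$

### Certificates

For a cell $Q$ with $v=v(Q)$, let $N(Q)$ be the set of cells of $I(v)$ at most $A$ steps from $Q$. The *features* of $Q$ are the linear forms
$$\frac{z_v(R)}{C_0}\quad(R\in N(Q)),\qquad\frac{c_v(R)-c_v(Q)}{|x_R-x_Q|}\quad(R\in N(Q)\setminus\{Q\}).$$
Features of the second kind are called *slopes*. The constant $C_0\ge1$ is fixed in Lemma 3.

Let $Y_Qz$ be the vector of the features of all ancestors of $Q$, and put $M_Q(z)=\|Y_Qz\|_\infty$. These depend only on the increments at $v(Q)$ and its ancestors.

A *certificate* is a weighting $m\ge0$ of the cells in the root box such that
$$\ell(z)\le\sum_Qm(Q)M_Q(z)\quad\text{for all }z.$$
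Its *mass* is $|m|=\sum_Qm(Q)$. Our algorithm searches for a certificate of nearly minimum mass.

**Lemma 3.** Every certificate has $|m|\ge(1-\varepsilon)\theta$.

*Proof.* By Kantorovich–Rubinstein duality there is a 1-Lipschitz function $\phi$ on $\mathbb R^d$ with $\sum_x\mu(x)\phi(x)=\mathrm{EMD}$. After subtracting a constant and truncating, $|\phi|\le\sqrt d\,s_0$.

Set $c_v(R)=\phi(x_R)$. By (S3), all $|z_v(R)|$ are bounded by a constant, which we take as $C_0$. Then $M_Q\le1$ for all $Q$, so $|m|\ge\ell(z)$. Finally $|\Phi-\phi|\le Cs_L\le C\varepsilon^2$, which gives $\ell(z)\ge(1-\varepsilon)\theta$. ∎

The next lemma says that the Lipschitz constraint need only be enforced where a certificate has weight.

**Lemma 4.** There is a number $\theta'\le(1+C\varepsilon)\theta$ such that, for every certificate $m$ and every $z$,
$$\ell(z)\le\theta'+C_1A\sum_{Q:\,M_Q(z)>1}m(Q)M_Q(z).$$

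*Proof.* Call $Q$ *good* if $M_Q(z)\le1$. Ancestors of good cells are good. Write $c(Q)=c_{v(Q)}(Q)$. For good $Q$, (2) and (S3) give $|c(Q_i)-c(Q_{i-1})|\le Cs_i$. Hence
$$|c(Q)-c(Q_i)|\le Cs_i,\qquad |c(Q)|\le C_2s_0.$$

We claim that, for a suitable $C_3$ and the metric $D(x,x')=(1+C_3/A)|x-x'|+C_3\tau(x,x')$, any two good cells satisfy
$$|c(Q)-c(Q')|\le D(x_Q,x_{Q'})+C_3(s_Q+s_{Q'}).\tag{4}$$
Let $i$ be the largest level at which $Q_i$ and $Q'_i$ both exist, share a box, and are at most $A$ steps apart. If there is no such level, then $|x_Q-x_{Q'}|\ge As_0\ge2C_2s_0$, and (4) holds.

Otherwise, the slope between $Q_i$ and $Q_i'$ gives $|c(Q)-c(Q')|\le|x_Q-x_{Q'}|+Cs_i$. By maximality of $i$, one of the following holds:
$$s_i\le s_Q+s_{Q'},\qquad s_i=\tau(x_Q,x_{Q'}),\qquad s_i\le2|x_Q-x_{Q'}|/A.$$
Each case gives (4).

Define
$$\psi(x)=\min\Big\{C_2s_0,\ \min_{Q\text{ good}}\big[c(Q)+C_3s_Q+D(x,x_Q)\big]\Big\}.$$
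This function is 1-Lipschitz for $D$, and $|\psi|\le C_2s_0$. By (4), $|\psi(x_Q)-c(Q)|\le C_3s_Q$ for good $Q$.

Define a potential $c'$, with increments $z'$, as follows. Put $c'_v(R)=c_v(R)$ if $R\in N(Q)$ for some good $Q$ with $v(Q)=v$. Otherwise put $c'_v(R)=\psi(x_{R^\circ})$. Inside a level-$j$ box we have $\tau\le s_j$, so in both cases
$$|c'_v(R)-\psi(x_{R^\circ})|\le CAs_j.$$
It follows that $M_Q(z')\le CA$ for every $Q$, and that $|\Phi'-\psi|\le CAs_L\le C\varepsilon$. Summing over the optimal matching and using (1), we obtain $\ell(z')\le(1+C\varepsilon)\theta=:\theta'$.

The features of $Q_i$ involve only the coefficients on $N(Q_i)$ and $N(Q_{i-1})$, in their respective boxes. So $M_Q(z-z')=0$ for good $Q$. For every other $Q$,
$$M_Q(z-z')\le M_Q(z)+CA\le C_1AM_Q(z).$$
Applying the certificate to $z-z'$ finishes the proof. ∎

## 3. Sampling rounds

Call each index $X=(v,R)$ of $g$ a *token*, and attach it to $v$ as a leaf. Give it probability $p(X)=|g_X|/\|g\|_1$. Let $p(v)$ be the total probability of the tokens in the subtree of $v$. Then $\sum_vp(v)\le L+1$. In §§3–5 we discard the boxes with $p(v)=0$, together with their cells.

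In a *$T$-round procedure with sample size $S$*, every box holds a state, initially independent of the input. In each round, every box $v$ does the following.

1. It draws $S$ fresh independent tokens from $p(\cdot\mid v)$.
2. It reads their names, their signs $\operatorname{sgn}g_X$, and the previous states of all boxes on their paths to the root.
3. It computes its new state.

The output is the final state of the root.

In one round, each box can estimate $L^C$ expectations $\mathbb E[h(X)\mid v]$, provided $h(X)$ is computable from what it reads. Suppose $\mathbb E[h^2\mid v]\le V$. Then the median of means with $S=O(LV/\delta^2)$ gives additive error $\delta$ at all $2^{O(L)}$ boxes, with probability at least $1-2^{-L}$.

We will always have $V\le L^{O(\log L)}$ and $\delta\ge L^{-C}$. So we take $S=L^{O(\log L)}$ and assume that all estimates succeed.

**Proposition 5.** A procedure with $T=\varepsilon^{-C}\sqrt L\log^3L$ rounds and $S=L^{O(\log L)}$ outputs $(1\pm C\varepsilon)\theta$ with probability at least $0.99$.

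Sections 4 and 5 prove this. The procedure maintains a certificate of the form
$$m(Q)=w(Q)\,p(v(Q)),\qquad w_0\le w(Q)\le W,\qquad w_0:=\frac{\varepsilon}{P^d(L+1)^2},$$
where $W\ge1$ and the box $v(Q)$ stores $w(Q)$.

Let $\mathcal H$ be the space of families $z=(z_v(R))$, with inner product $\langle z,z'\rangle=\sum_vp(v)\,z_v\cdot z'_v$ and norm $\|\cdot\|$.

## 4. The preconditioner

**Lemma 6.** In one round, the boxes can compute numbers $\rho_v(R)\in[w_0,L^CW]$ with
$$\sum_{v,R}p(v)\rho_v(R)\le CA^dL|m|,$$
and the rows of a linear map $U$ on $\mathcal H$ of the form
$$(Uz)_v(R)=\rho_v(R)^{1/2}z_v(R)+\big(\text{a linear form in the increments at proper ancestors of }v\big),$$
such that for all $z$ and all $\lambda>0$:

- **(a)** $\sum_Qm(Q)M_Q(z)^2\le L^C\|Uz\|^2$;
- **(b)** $m\{Q:M_Q(z)>\lambda\}\le CA^4\|Uz\|^2/\lambda^2$;
- **(c)** $|(Uz)_v(R)|\le C\rho_v(R)^{1/2}M_{R^\circ}(z)$.

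The map $U$ is triangular, so it is invertible, and $(U^{-1}a)_v$ can be computed along the path from the root to $v$. The essential point is that (b) contains no factor of $L$.

*Proof.* For a cell $Q$ and $j$ at most its level, write $v_j=v(Q_j)$ and
$$y_j(Q)=\nabla\varphi_{v_j}(x_Q),\qquad \zeta_j(Q)=\max_{R\in N(Q_j)}|z_{v_j}(R)|,\qquad\bar\zeta_j=\sum_{i\le j}2^{i-j}\zeta_i .$$
Put $y_{-1}=0$. By (2) and (S1), there is a constant $C_4\ge1$ with $|y_j-y_{j-1}|^2\le\frac12C_4\zeta_j^2$.

**Step 1: gradients and increments control the features.** Let $\Omega(Q_j)$ be the union of the cells of $v_j$ at most $A-1$ steps from $Q_j$. It is convex, and it lies in $\Omega(Q_i)$ for $i\le j$. On $\Omega(Q_i)$, the level-$i$ term of (2) has a $C\zeta_i/s_i$-Lipschitz gradient. Hence
$$|\nabla\varphi_{v_i}(x)-y_i(Q)|\le C\bar\zeta_j(Q)\,\frac{|x-x_Q|}{s_j}\qquad(i\le j,\ x\in\Omega(Q_j)).\tag{5}$$
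So $\varphi_{v_j}$ varies by at most $CAs_j(|y_j|+A\bar\zeta_j)$ on $\Omega(Q_j)$.

Each $B_R$ with $R\in N(Q_j)$ is nonzero on some cell of $\Omega(Q_j)$. Applying (S2) to $\varphi_{v_j}-\varphi_{v_j}(x_Q)$ therefore bounds the slopes, and we get
$$M_Q\le CA\max_j|y_j(Q)|+CA^2\max_j\zeta_j(Q).\tag{6}$$

**Step 2: the exact map.** For a box $v$ of level $j$, write $Q\preceq v$ if $Q$ has level at least $j$ and lies in $v$. Let $\rho_v(R)$ be any number between one and two times
$$\frac{C_4}{p(v)}\sum_{Q\preceq v:\ R\in N(Q_j)}m(Q).$$
This gives the stated bounds on $\rho$; the lower bound comes from the term $Q=R^\circ$. Define
$$t_v(R)=\frac1{p(v)}\sum_{Q\preceq v}m(Q)\,s_j\nabla B_R(x_Q)\cdot y_{j-1}(Q),\qquad a=\rho^{1/2}z+\rho^{-1/2}t,$$
with products taken coordinatewise. We first prove (a)–(c) with $a$ in place of $Uz$.

On $v\cap\operatorname{supp}B_R$, the slopes at the parent cell of $R^\circ$ and (S1) give $|\nabla\varphi_{v^-}|\le CM_{R^\circ}$. So $|t_v(R)|\le C\rho_v(R)M_{R^\circ}$. Together with $|z_v(R)|\le C_0M_{R^\circ}$, this gives (c).

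Put $\mathcal E=\|\rho^{1/2}z\|^2$. By the choice of $\rho$, we have $\mathcal E\ge C_4\sum_Qm(Q)\sum_j\zeta_j(Q)^2$. Telescoping over $j$ gives
$$0\le\sum_Qm(Q)\sum_j\big(|y_j|^2-|y_{j-1}|^2\big)\le2\langle t,z\rangle+\mathcal E/2 .$$
Hence $\|a\|^2\ge\mathcal E+2\langle t,z\rangle\ge\mathcal E/2$, and so
$$\sum_Qm(Q)\sum_j\zeta_j(Q)^2\le\mathcal E\le2\|a\|^2.\tag{7}$$
Since $|y_j|\le C\sum_i\zeta_i$, inequalities (6) and (7) give (a).

**Step 3: the maximal inequality.** We repeat the telescoping with a smooth stopping rule. For a point $x$ lying in the boxes $v_0\supset v_1\supset\cdots$, put
$$y_j^*(x)=\max_{i\le j}|\nabla\varphi_{v_i}(x)|,\qquad\chi_j(x)=\min\{1,(2-y_j^*(x)/\lambda)_+\},\qquad\chi_{-1}=1.$$
Let $Q$ have level $k$, and evaluate the $\chi_j$ at $x_Q$. Summation by parts gives
$$\Xi(Q):=\sum_{j\le k}\chi_{j-1}\big(|y_j|^2-|y_{j-1}|^2\big)=\sum_{j\le k}(\chi_{j-1}-\chi_j)|y_j|^2+\chi_k|y_k|^2.$$
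The sequence $\chi_j$ is nonincreasing, and it drops only when $|y_j|>\lambda$. So $\Xi(Q)\ge\lambda^2(1-\chi_k)$, and
$$\lambda^2\,m\{Q:\max_j|y_j(Q)|\ge2\lambda\}\le\sum_Qm(Q)\Xi(Q).\tag{8}$$
On the other hand, with $j$ denoting the level of $v$,
$$\sum_Qm(Q)\Xi(Q)\le\frac{\mathcal E}2+2\sum_{v,R}z_v(R)\sum_{Q\preceq v}m(Q)\,\chi_{j-1}(x_Q)\,s_j\nabla B_R(x_Q)\cdot y_{j-1}(Q).$$

In the last sum, replace $\chi_{j-1}(x_Q)$ by its infimum $\chi_{v,R}$ over $v\cap\operatorname{supp}B_R$. The last term becomes $2\sum_{v,R}p(v)\chi_{v,R}z_v(R)t_v(R)$. This is at most $\|a\|^2/2$, because $4zt\le a^2$ in each coordinate and $0\le\chi_{v,R}\le1$.

It remains to bound the error of this replacement. For $x_Q\in\operatorname{supp}B_R$, (5) gives
$$0\le\chi_{j-1}(x_Q)-\chi_{v,R}\le C\bar\zeta_j(Q)/\lambda.$$
This difference is zero unless $|y_{j-1}(Q)|<2\lambda$. So the error is at most $C\sum_Qm(Q)\sum_j\zeta_j\bar\zeta_j$. Since $\sum_j\bar\zeta_j^2\le4\sum_j\zeta_j^2$, (7) bounds it by $C\|a\|^2$.

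Thus the right side of (8) is at most $C\|a\|^2$. Together with (6), and Chebyshev's inequality applied to (7), this proves (b).

**Step 4: estimation.** The form $t_v(R)$ involves only the increments $z_{v_i}(R')$ with $i<j$ and $R'\in N((R^\circ)_i)$. Each of its coefficients has the form
$$\sum_{u\text{ in the subtree of }v}\frac{p(u)}{p(v)}\,h(u),$$
where $|h(u)|\le L^CW$ and $h(u)$ is computable from the state of $u$. The sum defining $\rho_v(R)$ has the same form. Such a quantity is the conditional expectation of a sum along the sampled path.

One round therefore gives valid values of $\rho$, and a form $\tilde t$ whose coefficients have error at most $\delta$. Set $Uz=\rho^{1/2}z+\rho^{-1/2}\tilde t$. We have
$$|\tilde t_v(R)-t_v(R)|\le\delta L^C\max_i\zeta_i(R^\circ).$$
Take $\delta$ to be a small enough inverse power of $L$. Then (c) persists. Also, (7) and $\rho,w\ge w_0$ give $\|Uz-a\|\le\|a\|/2$, so (a) and (b) persist. ∎

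## 5. Improving a certificate

We need Nesterov's accelerated method with errors. Such statements are known [DGN]. We include the short proof of the version we use.

**Lemma 7.** Let $G$ be differentiable and $\gamma$-strongly convex, with minimum $G^*$. Suppose that $\beta\ge\gamma$ and that, for all $x$ and $h$,
$$G(x+h)\le G(x)+\langle\nabla G(x),h\rangle+\tfrac\beta2\|h\|^2+\eta.$$
Put $q=\sqrt{\gamma/(4\beta)}$. Starting from $a=u=0$, iterate
$$x=\frac{a+qu}{1+q},\qquad a^+=x-\frac{\hat g}{2\beta},\qquad u^+=(1-q)u+qx-\frac{2q}\gamma\hat g,$$
where $\|\hat g-\nabla G(x)\|^2\le\gamma\eta$. After $k$ steps,
$$G(a)-G^*\le2(1-q)^k(G(0)-G^*)+3\eta/q,\qquad\|\nabla G(a)\|^2\le2\beta\,(G(a)-G^*+\eta).$$

*Proof.* The hypotheses give, for all $y$,
$$\tfrac\gamma4\|y-x\|^2-\eta\ \le\ G(y)-G(x)-\langle\hat g,y-x\rangle\ \le\ \beta\|y-x\|^2+2\eta.$$
Let $a^*$ be the minimizer and put $\bar u=(1-q)u+qx$. Use the upper bound at $a^+$, and the lower bound at $a$ and $a^*$ with weights $1-q$ and $q$. Since $x-a=q(u-x)$, this gives
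$$G(a^+)-G^*\le(1-q)(G(a)-G^*)+q\langle\hat g,\bar u-a^*\rangle-\tfrac{q\gamma}4\|x-a^*\|^2-\tfrac{\|\hat g\|^2}{4\beta}+3\eta.$$
Expanding the square and using convexity gives
$$\tfrac\gamma4\|u^+-a^*\|^2\le\tfrac{(1-q)\gamma}4\|u-a^*\|^2+\tfrac{q\gamma}4\|x-a^*\|^2-q\langle\hat g,\bar u-a^*\rangle+\tfrac{\|\hat g\|^2}{4\beta}.$$
Adding, the quantity $V=G(a)-G^*+\frac\gamma4\|u-a^*\|^2$ satisfies $V^+\le(1-q)V+3\eta$. Initially $V\le2(G(0)-G^*)$. This proves the first bound. For the second, apply the hypothesis at $a$ with $h=-\nabla G(a)/\beta$. ∎

**Lemma 8.** Let $m$ be a certificate as in §3, with $|m|\le L^C$. In $\varepsilon^{-C}\sqrt L\log^2L$ rounds, the boxes can compute a certificate $m'$ with $w_0\le w'\le L^CW$ and
$$|m'|\le(1+C\varepsilon)\theta+C\varepsilon|m|.$$

*Proof.* By Lemma 3 and (3), we have $|m|\ge1/(CL)$ and $\theta'\le2|m|$.

**The penalty.** Let $J\le L^C$ bound the length of the vectors $Y_Qz$. Put $\Lambda=C_1A/\varepsilon$ and $\sigma=\varepsilon/(\Lambda\ln(2J+1))$, and define
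$$\pi(y)=\Lambda\sigma\ln\Big(1+\sum_{i,\pm}e^{(\pm y_i-1+\varepsilon)/\sigma}\Big).$$
This function is convex and nonnegative, and it has three further properties.

- **(P1)** $\pi(0)\le\varepsilon$. If $\|y\|_\infty>1$, then $\pi(y)\ge\Lambda(\|y\|_\infty-1+\varepsilon)\ge C_1A\|y\|_\infty$.
- **(P2)** $\|\nabla\pi\|_1\le\Lambda$ and $h^{\top}\nabla^2\pi\,h\le(\Lambda/\sigma)\|h\|_\infty^2$.
- **(P3)** $(1-\varepsilon)\|\nabla\pi(y)\|_1\le\nabla\pi(y)\cdot y-\pi(y)+\varepsilon$.

The first two are the standard bounds for log-sum-exp. For (P3), normalize the terms inside the logarithm to a probability vector $\nu$, with $\nu_0$ corresponding to the term 1. Then
$$\pi(y)=\nabla\pi(y)\cdot y-(1-\varepsilon)\Lambda(1-\nu_0)+\Lambda\sigma\operatorname{Entropy}(\nu),$$
and $\|\nabla\pi(y)\|_1\le\Lambda(1-\nu_0)$.

Take $U$ from Lemma 6 and put $\gamma=\varepsilon^2/(A^dL)$. Writing $z=U^{-1}a$, define
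$$F(a)=\sum_Qm(Q)\pi(Y_Qz)-\ell(z),\qquad G(a)=F(a)+\tfrac\gamma2\|a\|^2.$$
By Lemma 4 and (P1), $F\ge-\theta'$ everywhere and $F(0)\le\varepsilon|m|$. With $r_Q=\nabla\pi(Y_Qz)$, the chain rule gives, for every $z'$,
$$\langle\nabla F(a),Uz'\rangle=\sum_Qm(Q)\,r_Q\cdot Y_Qz'-\ell(z').\tag{9}$$

**Smoothness.** Fix $h\in\mathcal H$ and write $M_Q=M_Q(U^{-1}h)$. By (P2),
$$F(a+h)-F(a)-\langle\nabla F(a),h\rangle\le\frac{2\Lambda}\sigma\sum_Qm(Q)\min(M_Q^2,M_Q).$$
Integrating Lemma 6(b) over $\lambda$ shows that, for any $\kappa\in(0,\frac12)$, the last sum is at most
$$\kappa^2|m|+CA^4\ln(1/\kappa)\|h\|^2.$$
So if $\eta$ is any fixed inverse power of $L$, then $G$ satisfies the hypothesis of Lemma 7 with $\beta=\varepsilon^{-C}\log^2L$.

**A gradient costs one round.** Let $e$ be the coordinate vector of $(v,R)$, so that $\|e\|^2=p(v)$. The vector $z^e=U^{-1}e$ vanishes outside the subtree of $v$. By (9), $\nabla F(a)_v(R)=\mathbb E[h(X)\mid v]$, where
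$$h(X)=\sum_{Q:\ v(Q)\text{ on the path of }X}w(Q)\,r_Q\cdot Y_Qz^e-\operatorname{sgn}(g_X)\,z^e_X.$$
This is computable from the states on the path of $X$.

Since $w\ge w_0$, we have $|h(X)|\le L^C\sum w(Q)M_Q(z^e)$, summed over the same cells. Cauchy–Schwarz and Lemma 6(a) then give
$$\mathbb E[h^2\mid v]\le\frac{L^CW}{p(v)}\sum_Qm(Q)M_Q(z^e)^2\le L^CW.\tag{10}$$
So one round estimates the gradient to within any fixed inverse power of $L$, both coordinatewise and in $\mathcal H$. The other operations in Lemma 7 are local to each box.

**Optimization.** Let $\delta$ be a small enough inverse power of $L$, and choose $\eta$ smaller still. By Lemma 7, after $O(q^{-1}\log L)=\varepsilon^{-C}\sqrt L\log^2L$ rounds we have a point $a$ with $G(a)\le G^*+\delta$ and $\|\nabla G(a)\|\le\delta$. In particular,
$$\tfrac\gamma2\|a\|^2\le F(0)+\delta+\theta'\le4|m|.$$
So $\xi:=\nabla F(a)=\nabla G(a)-\gamma a$ satisfies
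$$\|\xi\|\le3\sqrt{\gamma|m|},\qquad\langle\xi,a\rangle\le\delta\|a\|\le\varepsilon|m|.\tag{11}$$

**The new certificate.** In one more round, compute an estimate $\tilde\xi$ of $\xi$ with coordinatewise error at most $\delta$. For each cell $Q$, with $v=v(Q)$, put
$$w'(Q)=w(Q)\|r_Q\|_1+C_5\sum_{R\in I(v):\,R^\circ=Q}\rho_v(R)^{1/2}\big(|\tilde\xi_v(R)|+\delta\big)+w_0,$$
where $C_5$ is the constant in Lemma 6(c).

By (9), $\ell(z')=\sum_Qm(Q)\,r_Q\cdot Y_Qz'-\langle\xi,Uz'\rangle$ for every $z'$. Lemma 6(c) therefore shows that $m'$ is a certificate. By (10), $|\xi_v(R)|\le L^C\sqrt W$, so $w'\le L^CW$.

We bound the mass contributed by each of the three terms of $w'$. For the first, (P3), then (9) with $z'=z$, and then (11) give
$$(1-\varepsilon)\sum_Qm(Q)\|r_Q\|_1\le\langle\xi,a\rangle-F(a)+\varepsilon|m|\le\theta'+2\varepsilon|m|.$$
By Cauchy–Schwarz, (11) and the choice of $\gamma$, the second contributes at most
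$$C\sqrt{A^dL|m|}\,\big(\|\xi\|+\delta L^C\big)\le C\varepsilon|m|.$$
The third contributes at most $w_0P^d(L+1)\le C\varepsilon|m|$. ∎

*Proof of Proposition 5.* The constant weight $w\equiv C_0$ gives a certificate, since $\ell(z)\le\sum_vp(v)\|z_v\|_\infty$. Its mass is at most $L^C$.

Apply Lemma 8 $O(\log L)$ times. The mass stays below $L^C$, and $W$ stays below $L^{O(\log L)}$. By (3) and Lemma 3, the final certificate satisfies
$$(1-\varepsilon)\theta\le|m|\le(1+C\varepsilon)\theta.$$
Its mass is the expected sum of the weights $w(Q)$ stored along the path of a random token. The root estimates this to within $\varepsilon/L$ in one more round. ∎

## 6. Simulating the rounds by a linear sketch

We use Indyk's $\ell_1$-sketch [I06]. For integer vectors whose dimension and entries are bounded by $M$, it is a linear sketch that estimates the $\ell_1$-norm within $1\pm\kappa$ with probability at least $1-\kappa$. Its space, including the seed, and its running times are $\mathrm{poly}(1/\kappa,\log M)$. After scaling by a power of two, the entries of $g$ are integers of size at most $n\Delta^C$.

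**Proposition 9.** Let $T,\log S\le L^C$, and let $1\le b\le L$ be an integer. There is a linear sketch of $g$ of size
$$\exp\Big(O\big(Tb+T\log(SL)+(L/b)\log L\big)\Big)\cdot(\log n)^C$$
that, with probability at least $0.99$, recovers all the samples, with their signs, on which the output of a $T$-round procedure with sample size $S$ depends. The same bound holds for the update and recovery times.

*Proof.* The output depends on the root's samples in round $T$. It then depends on the round-$(T-1)$ samples of the boxes on their paths, and so on.

Each such sample has an *address*, which is a sequence of *labels* $(t,j,i)$ with $t=T,T-1,\dots$. The label $(t,j,i)$ means: take the level-$j$ box on the path of the previous token, if there is one, and take its $i$-th sample in round $t$. The first label has $j=0$ and refers to the root. There are at most $\mathcal N=(2S(L+1))^T$ addresses.

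**Generating the samples.** Call a box a *hub* if its level is divisible by $b$. There are $H=\lfloor L/b\rfloor+1$ hub levels. The *successors* of a hub $h$ are the hubs and tokens whose nearest proper hub ancestor is $h$. A hub has at most $K=2^{db}((P+2)^d+1)$ successors.

For every label $\lambda$ and every hub or token $u$, take an independent uniform variable $V_u^\lambda\in(0,1)$. Put $E_u^\lambda=-\ln(1-V_u^\lambda)$, which is exponentially distributed.

A *race* at a box $v$, with label $\lambda$, is defined as follows. Let $h$ be the lowest hub containing $v$. The competitors are the successors $u$ of $h$ in the subtree of $v$. The winner is the one with the largest *score* $p(u)/E_u^\lambda$. Competitor $u$ wins with probability $p(u)/p(v)$.

To draw its sample with label $\lambda$, a box runs a race, then a race at the winner, and so on until a token wins. The resulting samples have the required distributions. They are independent, because different samples use disjoint variables.

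Put
$$\delta=\frac1{10^4\,\mathcal NHK},\qquad Z=\frac{K^T(3+\ln(1/\delta))^H}{\delta}.$$
The size claimed in the proposition is $Z^{O(1)}(\log n)^C$.

**The races have clear winners.** The addresses involve at most $\mathcal NH$ races. Each race uses variables independent of those that determined its location $v$. The smallest value of $E_u/p(u)$ is exponential with rate $p(v)$. Given the winner, the gap to the second smallest value is exponential with rate at most $p(v)$.

So, except with probability $(2K+2)\delta$, all $V_u$ in the race lie in $[\delta,1-\delta]$, the smallest value is at most $\ln(1/\delta)/p(v)$, and the gap is at least $\delta/p(v)$. Assume this for all the races. Then:

- the winning score is at least $p(v)/\ln(1/\delta)$;
- it exceeds every other score by at least $\delta^2p(v)$;
- the winner $u$ has $p(u)\ge\delta^2p(v)$.

To decide the race, it therefore suffices to know each $p(u)$ to within $\delta^3p(v)/4$.

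**Rescaling makes the races visible.** Fix an address $\alpha$. Let $h_0,h_1,\dots$ be the hubs on the path of its token. The step out of $h_q$ was decided by a race whose label $\lambda_q$ is the last label $(t,j,i)$ of $\alpha$ with $j<(q+1)b$. That race took place at the box $v_q$ of level $\max(j,qb)$ on the path.

The label $\lambda_q$ and the level of $v_q$ depend only on $\alpha$ and $q$, and not on the data. Moreover, $v_q\ne h_q$ for at most $T$ values of $q$.

By induction on the length of $\alpha$, its token equals any given $X$ with probability at most $p(X)$. Under $p$, and given $h_q$, the ratio $p(h_q)/p(v_q)$ has expectation at most $2^{db}+1\le K$. Here the ratio is taken to be 1 if the path ends above the level of $v_q$. Conditioning successively and applying Markov's inequality, we get, except with probability $\delta$,
$$\prod_qp(h_q)/p(v_q)\le K^T/\delta.\tag{12}$$

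For an arbitrary hub $h$ of level $qb$, with hub ancestors $u_0,\dots,u_q=h$, define the data-independent multiplier
$$\Gamma_\alpha(h)=\prod_{i<q}\Big\lceil1/\max\big(V^{\lambda_i}_{u_{i+1}},\delta\big)\Big\rceil.$$
Each factor has expectation at most $2+\ln(1/\delta)$. So, except with probability $\delta$ for each pair $(\alpha,q)$,
$$\sum_{h\text{ of level }qb}\Gamma_\alpha(h)\,p(h)\le Z.\tag{13}$$
Along the actual path of $\alpha$, the $i$-th factor is at least $1/E^{\lambda_i}_{h_{i+1}}$. By the bound on the winning score, this is at least $p(v_i)/(p(h_{i+1})\ln(1/\delta))$. With (12), we obtain
$$\Gamma_\alpha(h_q)\,p(v_q)\ge\ln(1/\delta)^{-q}\prod_{i\le q}\frac{p(v_i)}{p(h_i)}\ge\frac1Z.\tag{14}$$

**The sketch.** For each pair $(\alpha,q)$, do the following.

1. Multiply the entries of $g$ below each level-$qb$ hub $h$ by $\Gamma_\alpha(h)$, and drop all other entries.
2. Group the entries by the successor of $h$ that they lie under or equal.
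3. Hash the groups pairwise independently into $\lceil Z^7\rceil$ buckets.
4. For each bucket, keep the sum of its entries and an $\ell_1$-sketch with $\kappa=Z^{-6}$.

All of this is linear in $g$.

Fix the variables $V$, and hence all the races, and measure masses in units of $\|g\|_1$. Consider one competitor $u$ in one race. By (13) and Markov's inequality, the other groups in its bucket have total mass at most $Z^{-5}$, except with probability $1/Z\le\delta$.

If this holds and the $\ell_1$-sketch succeeds, the bucket gives $\Gamma_\alpha(h_q)p(u)$ to within $2Z^{-5}$. By (14), this error is less than $\Gamma_\alpha(h_q)\,\delta^3p(v_q)/4$. All competitors share the factor $\Gamma_\alpha(h_q)$, so the decoder finds the true winner. If the winner is a token, it outweighs the rest of its bucket, so the bucket sum gives its sign.

By induction, the decoder follows every address correctly. The total failure probability is at most $10\,\mathcal NHK\delta<0.01$.

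**The seed.** It suffices to keep each $V$ to precision $\delta^8$, rounded down. This changes each score by at most $C\delta^5p(v)$. It can only increase the factors of $\Gamma_\alpha$, and their expectations stay below $3+\ln(1/\delta)$.

Generating all the addressed samples inspects at most $\mathcal NHK$ variables, chosen adaptively. So $\mathcal NHK$-wise independence gives these samples, and the variables in their races, exactly the same joint distribution. Inequality (13) needs only $H$-wise independence. Such a family can be stored and evaluated in space and time $Z^{O(1)}$. ∎

### Proof of Theorem 1

Apply Proposition 9 to the procedure of Proposition 5, with $b=\lceil L^{1/4}/\log L\rceil$. The exponent in the size bound is at most $\varepsilon^{-C}L^{3/4}\log^2L$. Keep also an $\ell_1$-sketch of $g$. Inserting or deleting a point changes only $O(L)$ entries of $g$.

To answer a query, recover the addressed samples and compute the states that the root depends on, in order of rounds. Multiply the root's output by the estimate of $\|g\|_1$. With probability at least $0.9$, the result is $(1\pm C\varepsilon)\,\mathrm{EMD}$.

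Each state consists of $L^C$ numbers and takes $SL^C$ arithmetic operations to compute. On a successful run, all numbers are at most $\exp(L^C)$ in size, and a round amplifies rounding errors by at most $\exp(L^C)$. Indeed, a round uses only linear algebra of size $L^C$ with pivots at least $\sqrt{w_0}$, square roots of numbers at least $w_0$, and the Lipschitz operations $\nabla\pi$, absolute value, mean and median. The samples do not depend on the states. So $L^C$ bits of precision suffice, and the time bounds follow. ∎

## 7. Explicit matchings: proof of Theorem 2

We force a constant cost at each of $h$ scales while the optimum is at most $\sqrt h$. A similar accounting appears in the online lower bound of [PS].

Let $K$ be the least power of two with $K\ge6r\log_2n$, and let $h=\lfloor\log_K(n/2)\rfloor$. We may assume $h\ge1$. For $1\le j\le h$, let $u_j(x)=(-1)^{\lfloor K^jx\rfloor}$ on $[0,1)$. These functions are orthonormal, and $|\int_eu_j|\le\min(|e|,K^{-j})$ for every interval $e$.

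**The instance.** At time $t$, put $\sigma_j(t)=(-1)^{\lfloor t/K^j\rfloor}$. For each $j$ and each of the $K^j$ intervals on which $u_j$ is constant, place a red and a blue point at the two ends of the interval. The red point is on the left exactly when $\sigma_j(t)u_j=1$ there. This uses at most $2K^h\le n$ pairs.

The number of red points minus the number of blue points to the left of $x$ is
$$f_t(x)=\sum_j\sigma_j(t)u_j(x).$$
So the optimal cost is $\|f_t\|_1\le\|f_t\|_2=\sqrt h$.

Put $\Theta=K^h$ and run through the times $0\le t<2\Theta$. Flipping $\sigma_j$ takes $2K^j$ updates. Including the initial insertions, there are at most $6h\Theta$ updates. The algorithm therefore makes at most $6rh\Theta$ edge changes in expectation.

**Each scale must be paid for.** Let $\mathcal M_t$ be the algorithm's matching at time $t$. Then $f_t$ is the sum of the indicator functions of its edges, signed by orientation. Define
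$$\kappa_j(\mathcal M)=\sum_{e\in\mathcal M:\ |e|>K^{-j-1}}\min(|e|,K^{-j}).$$
Summing a geometric series gives $\sum_j\kappa_j(\mathcal M)\le3\operatorname{cost}(\mathcal M)$.

For $t<\Theta$ and $t'=t+K^j$, we have $\sigma_j(t')=-\sigma_j(t)$. Hence
$$2=\Big|\int(f_t-f_{t'})u_j\Big|\le K^{-j-1}|\mathcal M_t\triangle\mathcal M_{t'}|+\kappa_j(\mathcal M_t)+\kappa_j(\mathcal M_{t'}).$$
Sum over $t<\Theta$ and over $j$, and take expectations. For a given $j$, each edge change is counted at most $K^j$ times. If the approximation ratio is $\alpha$, we obtain
$$2h\Theta\le\frac{6rh^2\Theta}K+12\,\Theta\,\alpha\sqrt h.$$
Since $K\ge6rh$, this gives $\alpha\ge\sqrt h/12$. ∎
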